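\documentclass{amsart}
\usepackage{amssymb, amsthm, amsmath}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem*{rems}{Remarks}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{lem}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}

\newcommand{\id}{\operatorname{id}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\Cob}{\mathrm{Cob}^{PL}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Deformation of maps to branched coverings in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a map between closed connected oriented PL $n$-manifolds, $n \geq 3$, is homotopic to a simple branched covering if it is surjective on fundamental groups and has degree at least $n$. The bound is sharp. This extends a theorem of Edmonds from dimension $3$ to all dimensions, with no restriction on the target. The result also holds for non-orientable manifolds and relative to the boundary. We deduce that in degrees greater than $n$ such branched coverings are classified up to concordance by their homotopy classes. In the same range we determine the cobordism groups of PL branched coverings.
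\end{abstract}

\maketitle

\section{Introduction}

Let $M$ and $N$ be compact PL $n$-manifolds. A PL map $f \colon M \to N$ with $f^{-1}(\partial N) = \partial M$ is a \emph{branched covering} if it is finite-to-one and is a local homeomorphism outside a subpolyhedron of codimension at least $2$. It is \emph{$d$-fold} if a general point of each component of $N$ has $d$ preimages. It is \emph{simple} if the points with fewer than $d-1$ preimages form a set of codimension at least $3$. We study the question of which maps are homotopic to branched coverings.

Suppose that $M$ and $N$ are connected. A map $f \colon (M,\partial M) \to (N,\partial N)$ is \emph{orientation-true} if $f^*w_1(N) = w_1(M)$, which is automatic for orientable manifolds. Its \emph{degree} $d \geq 0$ is then defined by $f_*[M] = \pm d[N]$ in homology twisted by the orientation character. A $d$-fold branched covering is orientation-true and has degree $d$. A map is \emph{primitive} if it is surjective on fundamental groups.

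Our main result is the following.

\begin{thm} \label{thm:main}
Let $M$ and $N$ be compact connected PL $n$-manifolds, $n \geq 3$. Let $f \colon (M,\partial M) \to (N,\partial N)$ be a primitive orientation-true map of degree $d \geq n$ such that $f|_{\partial M}$ is a $d$-fold branched covering of $\partial N$. Then $f$ is homotopic rel $\partial M$ to a $d$-fold branched covering. If the manifolds are closed, then this branched covering can be chosen to be simple.
\end{thm}

\begin{rems}
1. The bound cannot be lowered for any $n$. There are maps $T^n \to S^n$ of every degree, but by Berstein and Edmonds \cite{be78} a branched covering $T^n \to S^n$ has at least $n$ sheets.

2. Let $f$ be any orientation-true map of degree $d>0$ between closed connected manifolds. Then $f_*\pi_1(M)$ has finite index $i$, and $f$ lifts to a primitive map of degree $d/i$ into a covering space of $N$. So $f$ is homotopic to a branched covering whenever $d/i \geq n$.
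\end{rems}

Two branched coverings $M \to N$ between closed manifolds are \emph{concordant} if they are the two ends of a branched covering $M \times I \to N \times I$.

\begin{thm} \label{thm:conc}
Let $M$ and $N$ be closed connected PL $n$-manifolds and let $d > n \geq 3$. The concordance classes of primitive $d$-fold branched coverings $M \to N$ correspond bijectively to the homotopy classes of primitive orientation-true maps of degree $d$.
\end{thm}

Let $\Cob(n,d)$ be the cobordism group of orientation-preserving $d$-fold branched coverings between closed oriented PL $n$-manifolds, where both the source and the target may vary. Let $B(d)$ be the base of the universal such branched covering (Definition \ref{def:univ}). We write $\Omega^{\infty}_d MSPL$ for the degree-$d$ component of the infinite loop space of oriented PL cobordism, and $\pi(i)$ for the number of partitions of $i$.

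\begin{thm} \label{thm:cob}
(a) The natural map $B(d) \to \Omega^{\infty}_d MSPL$ is $d$-connected.

(b) If $d > n \geq 3$, then
\[
\Cob(n,d) \cong \Omega^{SPL}_n(\Omega^{\infty}_0 MSPL) .
\]
This group is finite unless $n=4m$. In that case its rank is the coefficient of $t^m$ in $\prod_{i \geq 1} (1-t^i)^{-\pi(i)-1}$.
\end{thm}

\begin{thm} \label{thm:sc}
Let $N$ be a closed oriented simply-connected PL $n$-manifold, $n \geq 3$.

(a) Let $n=4$ and $d \geq 4$, and let $M$ be a closed connected oriented PL $4$-manifold. A homomorphism $H^2(N) \to H^2(M)$ is induced by an orientation-preserving simple $d$-fold branched covering if and only if it multiplies intersection numbers by $d$.

(b) There is a non-injective branched covering $N \to N$ if and only if there is a map $N \to N$ of degree at least $2$.
\end{thm}

The method has a parallel in Nagy's universal branched covering \cite{nagy17}. That object has one block for each singular stratum. The block combines a singular local model on some of the sheets with an ordinary covering formed by the remaining sheets. Branched coverings are then treated one stratum at a time, using an extension property of ordinary coverings.

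We use a similar separation of sheets, with strata of every codimension. We show that local models with at most $j$ sheets suffice in codimension $j$ (Theorem \ref{thm:generic}). In degrees greater than $n$ this leaves at least $i+1$ ordinary sheets over every $i$-dimensional stratum. An extension argument for these sheets lets us lower the degree by one, at the cost of adding $1$-handles to the source (Proposition \ref{prop:remove}). The handles are cancelled at the end (Proposition \ref{prop:cancel}).

\subsection*{Background}

Edmonds studied the deformation of maps to branched coverings for surfaces \cite{ed79a} and for $3$-manifolds \cite{ed79b}. The case $n=3$ of Theorem \ref{thm:main} is due to him. Gabai and Kazez \cite{gk87} classified simple branched coverings of surfaces. The question for general manifolds was raised, for example, by Sikora \cite{sikora01}. Walsh \cite{walsh76} deformed maps to light open maps in all dimensions $n \geq 3$, but these need not be finite-to-one.

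For $n \geq 4$ the earlier results known to us concern special targets. The classical target is the sphere, see Alexander \cite{alexander20} and Piergallini \cite{pi95}. Piergallini and Zuddas \cite{pz21} treated $\mathbb{C}P^2$ and some other basic $4$-manifolds. The closest result is that of Bais, Piergallini and Zuddas \cite{bpz26}, who proved the existence criterion of Theorem \ref{thm:sc}(a) for targets without $1$- and $3$-handles. Their branch sets are locally flat surfaces with at most nodes. We do not obtain such regularity, and in high dimensions singular branch sets cannot be avoided \cite{be78}. For cobordism of smooth branched coverings with non-singular branch set see Hilden and Little \cite{hl80} and Nagy \cite{nagy17}. The word ``simple'' has a different meaning in \cite{nagy17}.

Three ingredients are borrowed. Replacing a negatively oriented simplex by the complement of its image is Alexander's device \cite{alexander20}. Lemma \ref{lem:colour} is a known colouring lemma, compare \cite{go78} and \cite{hw10}. Attaching $2$-handles along symmetric circles goes back to Montesinos \cite{mo78} and Edmonds \cite{ed78}, and Section \ref{ss:handles} adapts it to arbitrary targets. We prove the versions that we need.

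\section{Definitions}

We work in the PL category. We use general position, regular neighbourhoods and handle cancellation as in Rourke and Sanderson \cite{rs72}.

\subsection{Generic branched coverings}

Let $f \colon M \to N$ be a $d$-fold branched covering, simplicial for some triangulations. It is non-degenerate and does not fold along any $(n-1)$-simplex, so it is a covering over the complement of the $(n-2)$-skeleton. It restricts to branched coverings between the boundaries and between links. Conversely, the cone on a branched covering between spheres of positive dimension is a branched covering.

\begin{defin}
The \emph{local degree} $\deg_x f$ is the number of preimages near $x$ of a general point near $f(x)$. The point $x$ is \emph{regular} if $\deg_x f = 1$, or equivalently if $f$ is a local homeomorphism at $x$. Otherwise it is \emph{singular}.
\end{defin}

The local degrees in each fibre add up to $d$. If $x \in \partial M$, then
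\[
\deg_x f = \deg_x (f|_{\partial M}) , \tag{1}
\]
because the general point may be taken next to a boundary $(n-1)$-simplex.

\begin{defin}
For $y \in N$ let $\nu_f(y)$ be the sum of the local degrees of the singular points over $y$. Thus $y$ has $d-\nu_f(y)$ regular preimages. Let
\[
Z_j = Z_j(f) = \{ y \in N \mid \nu_f(y) \geq j \} .
\]
We call $f$ \emph{generic} if $\dim Z_j \leq n-j$ and $\dim (Z_j \cap \partial N) \leq n-1-j$ for every $j$. A set of negative dimension is empty.
\end{defin}

The sets $Z_j$ are subcomplexes whenever $f$ is simplicial. We have $Z_0=N$, and $Z_1=Z_2$ is the branch set. A generic branched covering is simple.

\subsection{Spare sheets}

Let $N$ be connected, and let $f \colon M \to N$ be a branched covering.

\begin{defin}
Let $B \subset \interior N$ be an $n$-ball and let $A = N \setminus \interior B$. A \emph{spare sheet} of $f$ is a section $s \colon A \to M$ whose image consists of regular points. Different spare sheets are required to have disjoint images.

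Suppose that spare sheets $s_i \colon A_i \to M$ are given for $1 \leq i \leq k$. Replace each $s_i(A_i)$ by a copy of $B_i$, attached along $s_i(\partial B_i)$ and mapped to $N$ by the inclusion. The resulting map $g \colon C \to N$ is the \emph{core} of $f$.
\end{defin}

The core has a fold along each $\partial B_i$. If $k=0$, then it is $f$ itself.

We may enlarge $B_i$ to a regular neighbourhood and restrict $s_i$ accordingly. In $C$ this replaces one ball by another with the same boundary, and both are mapped into a ball of $N$. So the core changes only by a homeomorphism and a homotopy rel boundary.

\begin{defin}
A map $g' \colon C' \to N$ is obtained from $g \colon C \to N$ by \emph{adding $1$-handles} if the following exist:
\begin{itemize}
\item a cobordism $W$ from $C$ to $C'$, consisting of $C \times I$ and $1$-handles attached to $\interior C \times 1$;
\item a map $W \to N$ that extends $g$ and $g'$ and is independent of the second coordinate on $\partial C \times I$.
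\end{itemize}
We call $W$ the \emph{trace}.
\end{defin}

This relation is transitive, and it includes homotopy rel boundary.

\section{Modifying branched coverings}

\subsection{Disjoint sections}

A \emph{colouring} of a simplicial complex assigns colours to its vertices so that adjacent vertices get different colours.

\begin{lem} \label{lem:colour}
Let $S$ be a combinatorial $(i-1)$-sphere, coloured from a set of at least $i+1$ colours. Then $S$ is the boundary of a combinatorial $i$-ball $K$ such that $S$ is a full subcomplex of $K$ and the colouring extends to $K$.
\end{lem}

\begin{proof}
For $i=0$ take a point. For $i>0$ fix a colour $c$. The link of a vertex $v$ of colour $c$ does not use $c$. By induction it bounds an $(i-1)$-ball $K_v$, with new interior vertices, in which it is full and which is coloured without $c$.

The open stars of these vertices $v$ are disjoint. Replacing each star by $K_v$ gives a sphere $S'$ that does not use $c$. Let $w$ be a new vertex of colour $c$, and put
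\[
K = (w * S') \cup \bigcup_v (v * K_v) .
\]
Each cone $v*K_v$ is attached along a ball in the boundary, so $K$ is a ball, and $\partial K=S$. Every simplex outside $S$ has a new vertex, so $S$ is full.
\end{proof}

\begin{lem} \label{lem:sections}
Let $f \colon M \to N$ be a simplicial branched covering, and let $B \subset N$ be a subcomplex that is an $n$-ball. Let $U \subset M$ be a set of regular points whose complement is a subcomplex. Suppose that, for each $i$, every open $i$-simplex of $B$ has at least $i+1$ lifts to $U$.

Then $B$ has a triangulation $T$, in which the original simplices are subcomplexes, such that the dual cells $Q_v$ of the vertices of $T$ admit sections $s_v \colon Q_v \to U$ with pairwise disjoint images.
\end{lem}

\begin{proof}
We construct $T$ by induction over the original skeleta. Each new triangulation of a simplex is lifted to all simplices above it. At the same time we choose a point $\tilde v \in U$ over each vertex $v$ of $T$, so that no two chosen points are adjacent.

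Let $\sigma$ be an $i$-simplex whose boundary has been treated. As colours we use the simplices over $\sigma$ whose interiors lie in $U$. There are at least $i+1$ of them. Let $v$ be a vertex of $T$ in $\partial\sigma$. Since $\tilde v$ is regular, it lies in exactly one simplex over $\sigma$. This simplex is a colour because $U$ is open, and we assign it to $v$. Adjacent vertices get different colours, since otherwise their chosen lifts would be adjacent.

Extend the triangulation and the colouring over $\sigma$ by Lemma \ref{lem:colour}. Fullness ensures that we still have a simplicial complex. Lift each new vertex to the simplex given by its colour. A lift of a new edge lies in a single simplex over $\sigma$, so it cannot join two chosen points. This completes the induction.

As $\tilde v$ is regular, its dual cell in $f^{-1}(B)$ is mapped homeomorphically onto $Q_v$. This cell lies in the open star of $\tilde v$, hence in $U$. Dual cells of non-adjacent vertices are disjoint.
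\end{proof}

\subsection{Removing a sheet}

\begin{prop} \label{prop:remove}
Let $d \geq n \geq 3$ and $k \geq 1$. Let $f \colon M \to N$ be a generic $(d+k)$-fold branched covering with $k$ spare sheets. Then there is a generic $(d+k-1)$-fold branched covering $f' \colon M' \to N$ with $k-1$ spare sheets, whose core is obtained from the core of $f$ by adding $1$-handles.
\end{prop}

\begin{proof}
Let $B$ be the ball of the last spare sheet. Replace it by a derived neighbourhood, in a triangulation in which $B$ is full and the $Z_j$ are subcomplexes. Then
\[
\dim (Z_j \cap \partial B) \leq n-1-j \quad \text{for every $j$.}
\]
Let $U$ be the set of regular points that lie in no spare sheet. Triangulate so that $f$ is simplicial and the spare sheets are subcomplexes.

Consider an open $i$-simplex of $B$. If it lies in $\interior B$, then $\nu_f \leq n-i$ on it, and at most $k-1$ spare sheets lie above it. If it lies in $\partial B$, then $\nu_f \leq n-1-i$ on it, and at most $k$ spare sheets lie above it. In both cases the number of its lifts to $U$ is at least
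\[
d-n+i+1 \geq i+1 .
\]
So Lemma \ref{lem:sections} gives balls $Q_v$ and sections $s_v$. Put $Q_0 = N \setminus \interior B$, and let $s_0$ be the last spare sheet. The pieces $Q_\alpha$, where $\alpha$ is $0$ or a vertex of $T$, cover $N$ and have disjoint interiors. The sections $s_\alpha$ have disjoint images.

Let $r(y)$ be the number of pieces containing $y$. An intersection of $r$ dual cells $Q_v$ meets an $a$-dimensional subcomplex of $T$ in dimension at most $a-r+1$. Applying this to $Z_j \cap B$ and to $Z_j \cap \partial B$, we get
\[
\dim \{ y \in Z_j \mid r(y) \geq r \} \leq n-j-r+1 \qquad (j \geq 0,\ r \geq 1) . \tag{2}
\]

To define $M'$, delete from $M$ the topological interiors of all the $s_\alpha(Q_\alpha)$. Then identify $s_\alpha(y)$ with $s_\beta(y)$ whenever $y \in Q_\alpha \cap Q_\beta$. Let $f' \colon M' \to N$ be the map induced by $f$. The first $k-1$ spare sheets are not affected.

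We show that $M'$ is a manifold, and identify its core. Let $g \colon C \to N$ be the core of $f$. The manifold $C$ contains a copy of $B$, and it contains the balls $s_v(Q_v)$, which are disjoint from that copy. In $C \times I$, glue $Q_v \times 1 \subset B \times 1$ to $s_v(Q_v) \times 1$ by $s_v$, for one vertex $v$ at a time.

The sections are disjoint. Hence $B \times 1$ stays embedded throughout, and $s_v(Q_v) \times 1$ is untouched until its own step. So each step identifies two disjoint $n$-balls in the boundary of an $(n+1)$-manifold. Up to homeomorphism this is the attachment of a $1$-handle. The map $(x,t) \mapsto g(x)$ descends to the resulting cobordism $W$. The upper end of $W$ is $M'$ with the remaining spare sheets replaced by their balls. Therefore $M'$ is a manifold, and $W$ is the required trace.

Consider a general point of a wall $Q_\alpha \cap Q_\beta$. There the remaining half of the sheet through $s_\alpha$ lies over $Q_\beta$, and it is glued to a half-sheet lying over $Q_\alpha$. So $f'$ has no folds, and it is a $(d+k-1)$-fold branched covering. All regular points over $y$, except possibly the $r(y)$ points $s_\alpha(y)$, remain regular. Hence
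\[
\nu_{f'}(y) \leq \nu_f(y) + r(y) - 1 ,
\]
and (2) gives $\dim Z_j(f') \leq n-j$. Over $\partial N$ we have only removed a trivial sheet. So $f'$ is generic.
\end{proof}

\subsection{Removing $1$-handles} \label{ss:handles}

In this subsection $f \colon M \to N$ is a primitive generic $d$-fold branched covering between connected $n$-manifolds, with $n \geq 3$ and $d \geq 3$. We fix triangulations for which it is simplicial, and put $N_0 = \interior N \setminus Z_2$.

An \emph{ordinary branch point} is a point in the interior of an $(n-2)$-simplex of $Z_2$. It has exactly one singular preimage, of local degree $2$.

\begin{defin}
Consider disjoint arcs in $\interior N$ whose endpoints are ordinary branch points and whose interiors lie in $N_0$. Suppose that, for each arc, the same two lifts meet at both ends. These two lifts form a circle. The union of the circles is called a \emph{symmetric link}.
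\end{defin}

\begin{lem} \label{lem:symm}
Let $L \subset \interior M$ be a finite union of disjoint circles, each null-homotopic in $N$. Then $L$ is ambient isotopic to a symmetric link.
\end{lem}

\begin{proof}
Fix $y \in N_0$, with preimages $x_1, \ldots, x_d$. Let $\mathcal K$ be the groupoid of homotopy classes of paths in $M$ between these points whose images are null-homotopic in $N$. It is connected, because $f$ is primitive.

A \emph{ray} is a path from $y$ to an ordinary branch point that otherwise lies in $N_0$. Two of its lifts end at the singular point. Together they form a path from some $x_i$ to some $x_j \neq x_i$. Let $\Gamma \subset \mathcal K$ be the set of classes of these paths, taken in either direction. A ray also determines meridian loops in $N_0$. The lifts of such a loop from $x_i$ and $x_j$ represent the path just described and its inverse. Its other lifts are null-homotopic loops in $M$.

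\smallskip
\emph{Claim. Every morphism of $\mathcal K$ between distinct points lies in $\Gamma$.}

First, $\Gamma$ generates $\mathcal K$. Indeed, any morphism is represented by a path over $N_0$. The image of this path is null-homotopic in $N$, so in $\pi_1(N_0)$ it is a product of meridian loops.

Second, suppose that $g \colon x_i \to x_j$ and $g' \colon x_j \to x_l$ lie in $\Gamma$, and that $l \neq i$. Then $gg' \in \Gamma$. A suitable ray is a meridian loop of the ray of $g$, followed by the ray of $g'$.

Now write a morphism from $x_i$ to $x_j \neq x_i$ as a shortest word $g_1 \cdots g_t$ in $\Gamma$. By the second property this word goes back and forth between $x_i$ and $x_j$. Suppose that $t \geq 3$. Since $\mathcal K$ is connected and $d \geq 3$, some $h \in \Gamma$ goes from a third point to $x_i$ or to $x_j$. Composing with $g_1^{-1}$ if necessary, we may assume that it goes to $x_i$. The second property shows in turn that
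\[
hg_1, \qquad hg_1g_2, \qquad hg_1g_2g_3, \qquad h^{-1}(hg_1g_2g_3)
\]
lie in $\Gamma$. This contradicts minimality, so $t=1$ and the claim holds.

\smallskip
Each component of $L$ is therefore freely homotopic to a loop $g'(g'')^{-1}$, where $g', g'' \in \Gamma$ go from $x_1$ to $x_2$. The two corresponding rays form a path between ordinary branch points. As $n \geq 3$, a small perturbation turns these paths into disjoint arcs. So $L$ is homotopic to a symmetric link. If $n \geq 4$, then homotopic links are ambient isotopic, and we are done.

Let $n=3$. It suffices to show that a crossing change turns a symmetric link $L_0$ into a link isotopic to a symmetric one. A crossing change is a band sum of $L_0$ with the boundary of a small meridian disk $\delta$, along a band $\beta$. By general position, and by making the band and the disk thin, we may assume that $f$ embeds $\beta \cup \delta$ in $N_0$. We may also assume that the image meets the arcs $f(L_0)$ only in the foot of the band and the centre of the disk. Let $\beta' \cup \delta'$ be the other lift of this image that has its foot on $L_0$. It is disjoint from $\beta \cup \delta$.

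We can arrange that $\delta'$ misses $L_0$. Suppose that it does not, so that $\delta$ and $\delta'$ are the only lifts of $f(\delta)$ meeting $L_0$. Take $y$ on the core of $f(\beta)$. By the claim there is a ray whose path joins the sheet of $\beta'$ to a sheet other than those of $\beta$ and $\beta'$. Make this ray embedded and, apart from $y$, disjoint from $f(L_0 \cup \beta \cup \delta)$. Push a finger of $f(\beta)$ along it and across the branch set. The lift of the ray starting on $\beta$ consists of regular points, so $\beta$ changes by an isotopy. The lift $\beta'$ now continues on the third sheet, and ends at a disk that misses $L_0$.

Now form the band sum of $f(L_0)$ with $f(\partial\delta)$ along $f(\beta)$. The new arcs define a symmetric link. It differs from $L_0$ by the required crossing change and by an isotopy across the disk $\beta' \cup \delta'$.
\end{proof}

\begin{prop} \label{prop:cancel}
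Suppose that $f$ is obtained from a primitive map $g \colon C \to N$ by adding $1$-handles, where $C$ is connected. Let $W$ be the trace. Then there is a generic $d$-fold branched covering $V \to N \times I$ with the following properties.
\begin{itemize}
\item It is $f$ over $N \times 0$, it is $f|_{\partial M} \times \id$ over $\partial N \times I$, and it is generic over $N \times 1$.
\item $W \cup_M V$ is homeomorphic to $C \times I$ rel $C \times 0 \cup \partial C \times I$.
\end{itemize}
In particular, $g$ is homotopic rel $\partial C$ to a generic branched covering.
\end{prop}

\begin{proof}
For each $1$-handle choose a circle in $M$ that runs once over it and over no other handle. Since $g$ is primitive, the part of the circle in $C$ can be chosen so that the circle is null-homotopic in $N$. As $n \geq 3$, the circles can be made embedded and disjoint. Attaching $2$-handles along them, with any framings, cancels the $1$-handles. The same is true for any isotopic link. So by Lemma \ref{lem:symm} we may use a symmetric link.

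Let $E$ be a small regular neighbourhood of one of its arcs. Then
\[
(E, E \cap Z_2) \cong (D^2, \text{two points}) \times D^{n-2} ,
\]
and both meridians exchange the same two sheets. Let $\tau$ be the involution of the handle $H = D^2 \times D^{n-1}$ that reverses one coordinate in each factor. The quotient $H/\tau$ is a ball. The branched covering over $E$ consists of $d-2$ trivial sheets and the quotient map
\[
S^1 \times D^{n-1} \to (S^1 \times D^{n-1})/\tau \cong E .
\]

Attach $H/\tau$ to $N \times I$ along $E \times 1$. Attach $H$ and $d-2$ copies of $H/\tau$ to $M \times I$ along $f^{-1}(E) \times 1$. Extend $f \times \id$ by the quotient map and the identity maps, and do this for every arc. Each copy of $H/\tau$ is a ball attached along a boundary ball. So the target is still $N \times I$, and the source $V$ is $M \times I$ with the required $2$-handles.

Over the new points the branch set has codimension $2$, also in the boundary, and $\nu=2$ on it. So the extension is generic. The final assertion follows by mapping $W \cup V$ to $N$.
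\end{proof}

\subsection{Local models}

\begin{prop} \label{prop:fill}
Let $m \geq 1$ and let $S$ be a PL $m$-sphere. Every generic branched covering $f \colon S \to S^m$ extends to a generic branched covering between $(m+1)$-balls.
\end{prop}

\begin{proof}
Let $e$ be the degree. If $m=1$, then $f$ is the connected $e$-fold covering of the circle. It bounds a branched covering $G \colon D^2 \to D^2$ with $e-1$ ordinary branch points.

Let $m=2$. By the theorem of L\"uroth and Clebsch (see \cite{be79}), any two simple $e$-fold branched coverings $S^2 \to S^2$ differ by homeomorphisms of the source and the target. So $f$ is equivalent to the boundary of $G \times \id_I$, which is generic.

For $m \geq 3$ we use induction on $e$. If $e \leq m+1$, then the cone on $f$ is generic, because $\nu \leq m+1$ at the cone point.

Suppose that $e > m+1$. A section over a small ball missing the branch set is a spare sheet. Apply Proposition \ref{prop:remove} with $k=1$. We obtain pieces $Q_\alpha$, sections $s_\alpha$, and a generic $(e-1)$-fold branched covering $f' \colon M' \to S^m$. Here $Q_0$ is a ball too. Form
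\[
P = (S \times I) \cup D^{m+1}
\]
by gluing each $Q_\alpha \subset \partial D^{m+1}$ to $s_\alpha(Q_\alpha) \times 1$. The gluing along $Q_0$ alone gives a cylinder whose upper end is the core of $f$. In particular the core is a sphere. The other gluings are those in the proof of Proposition \ref{prop:remove}. So $P$ is homeomorphic to the trace constructed there, and $\partial P = S \sqcup M'$.

Proposition \ref{prop:cancel} gives a generic branched covering $V \to S^m \times I$ that extends $f'$, with $P \cup V \cong S \times I$. Its upper end is a generic $(e-1)$-fold branched covering between spheres. By induction we can cap it off with a generic branched covering between balls. The result is a generic branched covering $F \colon X \to D^{m+1}$ with boundary $f'$, such that $P \cup_{M'} X$ is a ball with boundary $S$.

The maps $f \times \id_I$, $\id_{D^{m+1}}$ and $F$ combine to a map between balls
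\[
P \cup_{M'} X \longrightarrow (S^m \times I) \cup_{S^m \times 1} D^{m+1} .
\]
Over a general point of $S^m \times 1$, one sheet of $S \times I$ continues into $D^{m+1}$ and the others continue into $X$. So this map is a branched covering extending $f$.

The dimension bounds hold away from $S^m \times 1$. By (1), a regular point of $f$ over $y$ stays regular unless it is one of the points $s_\alpha(y)$. Hence $\nu(y,1) \leq \nu_f(y)+r(y)$. By (2), the set where $\nu_f(y)=j$ and $r(y)=r$ has dimension at most $(m+1)-(j+r)$. So the extension is generic.
\end{proof}

\begin{thm} \label{thm:generic}
Let $f \colon M \to N$ be a branched covering such that $f|_{\partial M}$ is generic. Let $K \subset M$ be a compact polyhedron of regular points. Then $f$ is homotopic rel $\partial M \cup K$ to a generic branched covering $f'$ that agrees with $f$ near $K$. If the manifolds are closed, then $f'$ is concordant to $f$.
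\end{thm}

\begin{proof}
Triangulate so that $f$ is simplicial and $K$ is a subcomplex. Decompose $N$ into the dual cells of its simplices, together with the dual cells in $\partial N$ of the boundary simplices. Do the same for $M$. Since $f$ is injective on simplices, the preimage of a cell $D$ is a disjoint union of cells $\widetilde D$. Each of them is mapped to $D$ by a branched covering.

We will replace these maps by other branched coverings $f' \colon \widetilde D \to D$, by induction on $\dim D$. Any compatible collection of such maps gives a branched covering on $M$ and on each sphere $\partial \widetilde D$. There are no folds, because cells with a common face have different images.

The local degree at a point can be computed in any cell that contains it. For a top-dimensional cell this holds because the other cells with the same image are disjoint from it. For lower-dimensional cells it follows from (1) by induction. So $\nu_{f'}$ is defined on each cell as soon as that cell has been treated, and it is enough to achieve
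\[
\dim \{ y \in \interior D \mid \nu_{f'}(y) \geq j \} \leq \dim D - j \quad \text{for all $D$ and $j$.} \tag{3}
\]

Put $f'=f$ on $\partial M$. Condition (3) holds there, since $f|_{\partial M}$ is generic and dual cells are in general position with respect to subcomplexes. Also put $f'=f$ on every cell that $f$ maps homeomorphically. This includes the cells of dimension at most $1$ and all cells that meet $K$.

Let $D \not\subset \partial N$ be a cell whose faces have been treated, and let $\widetilde D$ be one of the remaining cells over it. By (3) for the faces, $f' \colon \partial \widetilde D \to \partial D$ is generic. Extend it to a generic branched covering $\widetilde D \to D$ by Proposition \ref{prop:fill}.

Compose these extensions, one after another, with homeomorphisms of $D$ that fix $\partial D$. Choose them so that, in $\interior D$, the sets $Z_a$ of each extension are in general position with respect to the sets $Z_b$ of the union of the previous ones. Their intersections then have codimension at least $a+b$. Since $\nu$ is additive under disjoint union, (3) holds for $D$.

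Both $f$ and $f'$ map each $\widetilde D$ into the ball $D$. So they are homotopic rel the unchanged cells. In the closed case, a concordance is constructed over the balls $D \times I$ by coning, in order of increasing dimension.
\end{proof}

\section{Applications}

\subsection{Existence and uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:generic} there is a concordance from $f|_{\partial M}$ to a generic branched covering. Inserting this concordance followed by its reverse in a collar changes $f$ by a homotopy rel $\partial M$. After cutting off the outer half of the collar, we may assume that $f|_{\partial M}$ is generic.

By a further homotopy rel $\partial M$, make $f$ a product on a collar, with $f^{-1}(\partial N)=\partial M$. By general position we may also make it non-degenerate and simplicial.

Choose the isomorphism of orientation systems for which $f_*[M]=d[N]$. It gives each $n$-simplex a sign, and the signs over a general point add up to $d$. The map folds along an $(n-1)$-simplex exactly when the two adjacent signs differ. The simplices in the collar are positive, because $f|_{\partial M}$ has exactly $d$ sheets.

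Let $\sigma_1, \ldots, \sigma_k$ be the negative simplices. Replace each $\sigma_i$ by a copy $N_i$ of $N \setminus \interior f(\sigma_i)$, attached along $\partial\sigma_i$ and mapped to $N$ by the inclusion. The result is a manifold, namely a connected sum of $M$ with $k$ copies of $N$. Along each face of $\sigma_i$, the images of $N_i$ and $\sigma_i$ lie on opposite sides. So all folds disappear and no new ones are created. We obtain a $(d+k)$-fold branched covering that is generic on the boundary.

Let $B_i$ be a regular neighbourhood of $f(\sigma_i)$. The copies of $N \setminus \interior B_i$ in the $N_i$ are $k$ spare sheets. The core is obtained from $M$ by replacing each $\sigma_i$ by another ball mapped into $B_i$. So, up to homeomorphism, the core is homotopic to $f$ rel $\partial M$.

Apply Theorem \ref{thm:generic}, with $K$ the union of the spare sheets. This makes the branched covering generic, and changes its core by a homotopy. Then apply Proposition \ref{prop:remove} $k$ times. We get a generic $d$-fold branched covering that is obtained from $f$ by adding $1$-handles. Its source is connected and it is primitive, since the same is true of $f$. By Proposition \ref{prop:cancel}, $f$ is homotopic rel $\partial M$ to a generic, hence simple, branched covering.
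\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conc}]
Concordant branched coverings are homotopic, and every homotopy class in question contains a branched covering by Theorem \ref{thm:main}. Let $h$ be a homotopy between two primitive $d$-fold branched coverings. The map $(x,t) \mapsto (h(x,t),t)$ from $M \times I$ to $N \times I$ is primitive and orientation-true, and has degree $d \geq n+1$. Theorem \ref{thm:main} deforms it rel boundary to a concordance.
\end{proof}

\subsection{The universal branched covering and cobordism}

We use the $\Delta$-set $\mathcal M$ of oriented mock bundles of fibre dimension $0$, see \cite[Chapter II]{brs76}. A $k$-simplex of $\mathcal M$ is a compact oriented $k$-manifold $X \subset \Delta^k \times \R^{\infty}$ with the following property: its part over each $j$-face $\sigma$ is a $j$-manifold, whose boundary is the part over $\partial\sigma$.

This is a Kan $\Delta$-set, and its realization is $\Omega^{\infty} MSPL$. Two simplices $X$ and $X'$ with the same boundary are homotopic rel boundary if and only if the closed manifold $X \cup (-X')$ bounds. Let $\mathcal M_d$ be the component of degree $d$.

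\begin{defin} \label{def:univ}
Let $B(d) \subset \mathcal M_d$ consist of the simplices for which $X \to \Delta^k$ is an orientation-preserving branched covering. The union of these maps is the \emph{universal $d$-fold branched covering} $E(d) \to B(d)$.
\end{defin}

A horn in $B(d)$ gives a branched covering over a ball $\Lambda \subset \partial\Delta^k$. Its product with $I$ fills the horn, since $(\Lambda \times I, \Lambda \times 0) \cong (\Delta^k,\Lambda)$. So $B(d)$ is Kan too.

\begin{proof}[Proof of Theorem \ref{thm:cob}]
(a) Let $X$ be a $k$-simplex of $\mathcal M_d$ with boundary in $B(d)$, where $k \leq d$. We must deform it rel boundary into $B(d)$.

For $k=0$ use $d$ positive points. For $k=1$ or $2$, the covering of $\partial\Delta^k$ extends to a branched covering, by arcs or by cones respectively. This extension is homotopic to $X$, because $\Omega^{SPL}_1=\Omega^{SPL}_2=0$. For $k \geq 3$, make $X$ connected by interior connected sums and apply Theorem \ref{thm:main}.

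(b) By Poincar\'e duality in bordism, a bordism class of maps $M \to N$ that have degree $d$ over each component of $N$ is the same as a homotopy class of maps $N \to \mathcal M_d$. The same holds relative to the boundary. So the cobordism group of all such maps is $\Omega^{SPL}_n(\mathcal M_d)$, as in Stong \cite{stong66}. We show that the forgetful map
\[
\Cob(n,d) \to \Omega^{SPL}_n(\mathcal M_d)
\]
is bijective.

Given a map, perform $0$-surgeries on its source so that, over each component of the target, the source is connected and the map is primitive. This does not change the cobordism class, and Theorem \ref{thm:main} now gives surjectivity. For injectivity, apply the same procedure in the interior of a null-cobordism of a branched covering. Theorem \ref{thm:main} applies because $d \geq n+1$.

All components of $\Omega^{\infty} MSPL$ are homotopy equivalent. Their homotopy groups are finitely generated, of rank $\pi(i)$ in degree $4i>0$ and of rank $0$ in other positive degrees. So the rational homology of $\Omega^{\infty}_0 MSPL$ is a polynomial algebra with $\pi(i)$ generators in degree $4i$. Tensoring with $\Omega^{SPL}_* \otimes \mathbb{Q}$ adds one generator in each degree $4i$. This gives the stated ranks.
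\end{proof}

\subsection{Simply-connected targets}

\begin{proof}[Proof of Theorem \ref{thm:sc}]
(a) The condition is clearly necessary. By Theorem \ref{thm:main} it remains to realize such a homomorphism by a map $f$ with $f_*[M]=d[N]$. This is standard obstruction theory. If $H_2(N)=0$, then $N \simeq S^4$, and maps of every degree exist.

Otherwise let $i \colon N \to K=K(H_2(N),2)$ be the canonical map. The homomorphism determines a map $u \colon M \to K$. The group $H_4(K)$ is free, and $H^4(K)$ is spanned by products of classes of degree $2$. So the hypothesis says that $u_*[M]=d\, i_*[N]$.

The only obstruction to lifting $u$ to $N$ is $u^*\kappa$, where $\kappa \in H^4(K;\pi_3(N))$ is the first $k$-invariant. It vanishes, because
\[
\langle u^*\kappa,[M] \rangle = d \langle i^*\kappa,[N] \rangle = 0 .
\]
Since $i_*[N] \neq 0$, any lift $f$ satisfies $f_*[M]=d[N]$.

(b) A non-injective branched covering has degree at least $2$. Conversely, a self-map of degree at least $2$ has an iterate of degree at least $n$, and Theorem \ref{thm:main} applies to that iterate.
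\end{proof}

\begin{thebibliography}{99}

\bibitem{alexander20} J.~W. Alexander, Note on Riemann spaces, \emph{Bull. Amer. Math. Soc.} \textbf{26} (1920), 370--372.

\bibitem{bpz26} V.~Bais, R.~Piergallini and D.~Zuddas, Branched coverings of simply connected $4$-manifolds, arXiv:2605.26337 (2026).

\bibitem{be78} I.~Berstein and A.~L. Edmonds, The degree and branch set of a branched covering, \emph{Invent. Math.} \textbf{45} (1978), 213--220.

\bibitem{be79} I.~Berstein and A.~L. Edmonds, On the construction of branched coverings of low-dimensional manifolds, \emph{Trans. Amer. Math. Soc.} \textbf{247} (1979), 87--124.

\bibitem{brs76} S.~Buoncristiano, C.~P. Rourke and B.~J. Sanderson, A geometric approach to homology theory, \emph{London Math. Soc. Lecture Note Series}, vol.~18, Cambridge University Press, 1976.

\bibitem{ed78} A.~L. Edmonds, Extending a branched covering over a handle, \emph{Pacific J. Math.} \textbf{79} (1978), 363--369.

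\bibitem{ed79a} A.~L. Edmonds, Deformation of maps to branched coverings in dimension two, \emph{Ann. of Math. (2)} \textbf{110} (1979), 113--125.

\bibitem{ed79b} A.~L. Edmonds, Deformation of maps to branched coverings in dimension three, \emph{Math. Ann.} \textbf{245} (1979), 273--279.

\bibitem{gk87} D.~Gabai and W.~H. Kazez, The classification of maps of surfaces, \emph{Invent. Math.} \textbf{90} (1987), 219--242.

\bibitem{go78} J.~E. Goodman and H.~Onishi, Even triangulations of $S^3$ and the coloring of graphs, \emph{Trans. Amer. Math. Soc.} \textbf{246} (1978), 501--510.

\bibitem{hw10} A.~Hatcher and N.~Wahl, Stabilization for mapping class groups of $3$-manifolds, \emph{Duke Math. J.} \textbf{155} (2010), 205--269.

\bibitem{hl80} H.~M. Hilden and R.~D. Little, Cobordism of branched covering spaces, \emph{Pacific J. Math.} \textbf{87} (1980), 335--345.

\bibitem{mo78} J.~M. Montesinos, $4$-manifolds, $3$-fold covering spaces and ribbons, \emph{Trans. Amer. Math. Soc.} \textbf{245} (1978), 453--467.

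\bibitem{nagy17} Cs.~Nagy, Cobordism groups of simple branched coverings, arXiv:1707.02450 (2017).

\bibitem{pi95} R.~Piergallini, Four-manifolds as $4$-fold branched covers of $S^4$, \emph{Topology} \textbf{34} (1995), 497--508.

\bibitem{pz21} R.~Piergallini and D.~Zuddas, Branched coverings of $CP^2$ and other basic $4$-manifolds, \emph{Bull. Lond. Math. Soc.} \textbf{53} (2021), 825--842.

\bibitem{rs72} C.~P. Rourke and B.~J. Sanderson, Introduction to piecewise-linear topology, Springer-Verlag, 1972.

\bibitem{sikora01} A.~Sikora, Question to the algebraic topology discussion list, 11 February 2001, \texttt{www.lehigh.edu/\textasciitilde dmd1/as211.txt}.

\bibitem{stong66} R.~E. Stong, Cobordism of maps, \emph{Topology} \textbf{5} (1966), 245--258.

\bibitem{walsh76} J.~J. Walsh, Light open and open mappings on manifolds. II, \emph{Trans. Amer. Math. Soc.} \textbf{217} (1976), 271--284.

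\end{thebibliography}
\end{document}
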